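\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corr}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\def\K{\mathbb K}\def\Z{\mathbb Z}\def\R{\mathbb R}
\def\F{\mathcal F}\def\W{\mathcal W}\def\D{\mathcal D}\def\cH{\mathcal H}
\def\ve{\varepsilon}\def\w{\omega}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tw}{Tw}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Cone}{Cone}\DeclareMathOperator{\Symp}{Symp}

\title{Dehn twists and projective twists generate\\ the symplectic autoequivalences of tree plumbings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a plumbing, along any finite tree, of cotangent bundles of spheres and of complex, quaternionic or octonionic projective spaces of dimension $n\ge3$. We prove that every compactly supported symplectomorphism of $X$ acts on the compact and wrapped Fukaya categories as a composition of twists along the zero sections. This holds for $A_\infty$-functors and over any field. We also identify each twist, including its connecting maps, with the corresponding spherical twist or $\mathbb P$-twist.

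For $ADE$ Milnor fibers, Mak and Wu proved split generation by Dehn twists and asked whether this stronger statement holds. Our theorem answers their question in every complex dimension $n\geq 3$.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivations and overview}

A Lagrangian submanifold with periodic geodesic flow determines a compactly supported symplectomorphism, its twist. Mak and Wu \cite{MW} realized the graph of the twist along a sphere or a projective space as an iterated surgery of the diagonal. They deduced that the twist acts on the Fukaya category by an iterated cone.

They also proved a weak converse. On a Milnor fiber of type $ADE$, the functor $\Phi_\phi$ of any compactly supported symplectomorphism $\phi$ is \emph{split generated} by compositions of Dehn twists \cite[Theorem 1.5]{MW}. They asked whether $\Phi_\phi$ is always \emph{isomorphic} to one such composition \cite[Question 1.4]{MW}. We prove this, with no restriction to Dynkin diagrams and with projective twists included.

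Let $T$ be a finite tree and let $n\ge3$. To each vertex $v$ assign an $n$-dimensional manifold
\[
Q_v\in\{S^n,\ \mathbb{CP}^m,\ \mathbb{HP}^m,\ \mathbb{OP}^2\},\qquad m\ge2 .
\]
Different vertices may carry different manifolds. We call the completed plumbing $X$ of the $T^*Q_v$ along $T$ a \textbf{rank-one plumbing}, and the $Q_v$ its \textbf{cores}. Let $\tau_v$ be the Dehn twist or projective twist along $Q_v$.

\begin{thm}\label{t:main}
Let $X$ be a rank-one plumbing and $\K$ a field. For every $\phi\in\Symp_c(X)$ there is a composition $\tau$ of the twists $\tau_v^{\pm1}$ such that
\[
\Phi_\phi\cong\Phi_\tau
\]
as $A_\infty$-functors over $\K$, both on the compact Fukaya category $\F(X)$ and on the wrapped Fukaya category $\W(X)$.
\end{thm}

One cannot replace isomorphism of functors by symplectic isotopy, because of the exotic twists of Dimitroglou Rizell and Evans \cite{DRE}.

\subsection{Cone relations and connecting maps}

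Huybrechts and Thomas \cite{HT} predicted the action of a projective twist, and Harris \cite{Ha} formulated the prediction for $A_\infty$-categories. In \cite[Theorem 1.6]{MW} it is confirmed up to the connecting maps. For rank-one plumbings our argument determines these maps.

\begin{thm}\label{t:cone}
Let $Q=Q_v$ be a projective core of a rank-one plumbing $X$, and let $h\in H^d(Q)$ generate its cohomology ring. Then on $\Tw\F(X)$,
\[
\Phi_{\tau_v}\cong\Cone\Big(\hom(Q,-)\otimes Q[-d]\xrightarrow{\ h^\vee\otimes1-1\otimes h\ }\hom(Q,-)\otimes Q\xrightarrow{\ ev\ }\mathrm{id}\Big).
\]
\end{thm}

For a spherical core the same proof recovers Seidel's formula \cite{Se08}. So every $\Phi_\phi$ is a composition of explicit cones and their inverses.

\subsection{Milnor fibers and Lagrangian spheres}

An $ADE$ Milnor fiber is the plumbing of spheres along the Dynkin diagram.

\begin{corr}\label{c:ADE}
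Question 1.4 of \cite{MW} has a positive answer for every $ADE$ Milnor fiber $X$ of complex dimension $n\geq3$, over any field. Moreover, the monodromy homomorphism from the Artin group to $\pi_0\Symp_c(X)$ has a left inverse.
\end{corr}

In type $A$ the left inverse is due to Keating, Smith and Wemyss \cite{KSW}, who asked about other singularities. Their proof uses the action on stability conditions, which does not detect functors that fix all the cores.

\begin{thm}\label{t:spheres}
Let $L$ be a closed exact Lagrangian brane in a rank-one plumbing with $H^*(L;\K)\cong H^*(S^n;\K)$. Then, up to shift, $L$ is quasi-isomorphic to the image of a spherical core under a composition of the $\tau_v^{\pm1}$.
\end{thm}

Earlier results of this kind concern Dynkin and affine type $A$ configurations of spheres. See \cite{AS,Se12} on the symplectic side and \cite{IU,BDL,HW} on the algebraic side.

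\subsection{Outline of the proof}

We record compact support by plumbing a new sphere onto each core and extending $\phi$ by the identity. The task is then to return the images of the new spheres to their original positions, using only twists along the old cores.

Section \ref{s:linear} does this algebraically when all projective cores are planes. After a change of grading the category is then $2$-Calabi--Yau, and a projective plane behaves like a short simple root. Comparing the top and bottom cohomology of an object is the method of Hara and Wemyss \cite{HW} in Dynkin type. To go beyond Dynkin type we use the harmonic heights introduced in \cite{O} for the $K(\pi,1)$ conjecture. Our convexity step and our induction over layers are modelled on the isolated-layer obstruction of that paper. We prove what we need directly and use none of its theorems.

Section \ref{s:planes} reduces projective spaces of higher dimension to planes, by deforming the relation $h^m=\w$ to $h^m+\lambda h^2=\w$. The point is that no terms of a spherical complex cancel under this deformation. Section \ref{s:rigid} passes from objects to functors. There are nontrivial $A_\infty$-automorphisms acting trivially on the cohomology of the cores, and we exclude them with the Calabi--Yau trace.

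\begin{rmk}
We do not treat $n=2$, real projective cores, or graphs with cycles. For $n=2$ and type $A$, the symplectic mapping class group itself is known \cite{Ev,Wu}.
\end{rmk}

\noindent\textbf{A note on coefficients.} The field $\K$ is arbitrary, so it may be $\Z/2$ as in \cite{MW}. Signs are defined using the class in $H^2(X;\Z/2)$ which restricts to $w_2(Q_v)$ on each core.

\medskip
\noindent\textbf{Conventions.} Branes are exact, $\Z$-graded and relatively spin. Since $H^1_c(X)=0$, every $\phi\in\Symp_c(X)$ is exact and has a unique grading which is trivial near infinity. We always use that grading.

\section{Review of plumbings and their Fukaya categories}\label{s:review}

\subsection{The algebra of the cores}

Put $m_v=1$ if $Q_v$ is a sphere. Otherwise write $H^*(Q_v)=\K[h_v]/h_v^{m_v+1}$, where $m_v\geq2$ and $h_v$ has degree $d_v\in\{2,4,8\}$. We call $v$ a \emph{sphere vertex} or a \emph{projective vertex} accordingly.

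The algebra $A=\bigoplus_{u,v}HF^*(Q_u,Q_v)$ has the following basis: idempotents $e_v$, one arrow in each direction for each edge, and elements $h_v^j$ ($0<j<m_v$) and $\w_v$ of $e_vAe_v$. Here $\w_v$ has degree $n$. By Poincar\'e duality, and since $T$ is a tree, we can scale the basis so that
\[
pq=\w_v
\]
whenever $p,q$ are the two arrows of an edge and $pq\in e_vAe_v$. Powers of $h_v$ multiply as usual, and $h_v^{m_v}$ is a unit multiple of $\w_v$. Over an algebraically closed field we take $h_v^{m_v}=\w_v$. All other products of non-idempotent basis elements vanish. In particular each $h_v$ is central, and $A$ is a symmetric algebra with trace $\w_v\mapsto1$.

For counting degrees we may formally shift the cores by half-integers so that every arrow has degree $n/2$. When $n\ge4$, every non-idempotent basis element then has degree at least $2$.

When $n=3$ all cores are spheres, and an element of path length $\ell$ has degree $3\ell/2$. Consider an operation on $s$ non-idempotent inputs with nonzero output. Since $T$ is bipartite, the total length of the inputs exceeds that of the output by an even number $2r$. Thus
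\begin{equation}\label{e:three}
\text{the operation has degree }-3r,\qquad\text{and}\qquad s\le 2r+2 .
\end{equation}

\begin{lemma}\label{l:formal}
The $A_\infty$-algebra of the cores is formal, over any field and over $\Z_{(p)}$.
\end{lemma}

\begin{proof}
Take a strictly unital minimal model, and let $s\ge3$. If $n=3$, then \eqref{e:three} gives $\mu^s=0$.

Let $n\ge4$. If two inputs of $\mu^s$ are arrows, the output has degree at least $n+s-2>n$. If exactly one input is an arrow, the output is a multiple of that arrow and has degree greater than $n/2$. In both cases it vanishes.

It remains to treat a vertex algebra $H=\K[h]/h^{m+1}$. Since $\K[h]$ is free, the projection $\K[h]\to H$ extends to an $A_\infty$-morphism. Its components vanish for degree reasons when an input is divisible by $h^{m+1}$. So it descends to an isomorphism between the formal structure on $H$ and the given one. Extend this change of coordinates to $A$ by zero higher components on all other inputs. The other higher products still vanish by the degree count.
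\end{proof}

\subsection{Generation}

Let $L_v$ be a cotangent fiber of $Q_v$ away from the plumbing points. We use the following part of the computation of wrapped Fukaya categories of plumbings \cite{KL}; see also \cite{AS,BJK}. The $L_v$ generate $\W(X)$. For suitable gradings, their endomorphism algebra $\Gamma$ has cohomology in degrees $\le0$, of finite dimension in each degree, and $H^0(\Gamma)$ is the path algebra of an orientation of $T$.

\begin{lemma}\label{l:generate}
Every closed brane is quasi-isomorphic to a twisted complex of cores. If $\Phi_\phi$, restricted to the full subcategory of cores, is isomorphic to the inclusion, then $\Phi_\phi\cong\mathrm{id}$ on $\F(X)$ and on $\W(X)$.
\end{lemma}

\begin{proof}
The cores correspond to one-dimensional $\Gamma$-modules, and up to shift these are all the simple $H^0(\Gamma)$-modules. By truncation, every $\Gamma$-module with finite-dimensional cohomology is an iterated cone of them. This proves the statements about $\F(X)$.

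For $L\in\W(X)$ let $\mathcal Y(L)$ be the restriction of $\hom(L,-)$ to twisted complexes of cores. The truncations $L_r=\tau_{\ge-r}L$ are such twisted complexes. We have $L=\operatorname{holim}L_r$ and $\mathcal Y(L)=\operatorname{hocolim}\mathcal Y(L_r)$. The Yoneda lemma gives
\[
\hom(\mathcal Y(L),\mathcal Y(L'))=\operatorname{holim}\hom(L',L_r)=\hom(L',L),
\]
so $\mathcal Y$ is fully faithful. The hypothesis gives $\mathcal Y\circ\Phi_\phi\cong\mathcal Y$, hence $\Phi_\phi\cong\mathrm{id}$.
\end{proof}

We can therefore view $\Tw\F(X)=\Tw A$ as a category of dg right $A$-modules, with $Q_v$ corresponding to $P_v=e_vA$. Each object has a minimal model
\[
E=\Big(\bigoplus_v V_v\otimes P_v,\ \delta\Big),
\]
where $\delta$ has entries in the radical. The \emph{multiplicity space} $V_v=V_v(E)$ is the cohomology of $E\otimes_A\K_v$, for the simple module $\K_v$. The one-dimensional $A_\infty$-module $\hom(L_v,-)$ equals $\K_v$ for degree reasons. Hence, with suitable gradings,
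\begin{equation}\label{e:mult}
V_v(L)\cong HF^*(L_v,L)
\end{equation}
for every closed brane $L$.

\subsection{Algebraic twists}

Define
\begin{align*}
T_vE&=\Cone\big(Ee_v\otimes P_v\xrightarrow{ev}E\big)&&(m_v=1),\\
T_vE&=\Cone\big(Ee_v\otimes P_v\xrightarrow{h_v\otimes1-1\otimes h_v}Ee_v\otimes P_v\xrightarrow{ev}E\big)&&(m_v\ge2).
\end{align*}
The second line denotes the total complex, with the first term shifted by the degree of $h_v$. These formulas make sense for dg modules and for bounded complexes of projective modules, graded or not. In each setting they define autoequivalences \cite{ST,HT,Gr}. On $\Tw A$ one has
\begin{equation}\label{e:shift}
T_vP_v\cong P_v[1-n]\quad(m_v=1),\qquad T_vP_v\cong P_v[2-n-d_v]\quad(m_v\ge2).
\end{equation}

The functor $T_v$ leaves $V_u$ unchanged for $u\neq v$. It also commutes with multiplication by each $h_w$. For $w\ne v$ this holds strictly. For $w=v$ it holds up to the homotopy given by the identity map between the first two terms.

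For a set $I$ of vertices, $B_I$ denotes the free group on the $T_v$ with $v\in I$.

\subsection{Properties of geometric functors}

We use four standard facts.

\begin{itemize}
\item[(G1)] If $X\subset X^+$ is a sub-plumbing, then $\F(X)\to\F(X^+)$ is fully faithful, by the integrated maximum principle \cite{ASe}. A symplectomorphism supported in $X$ acts compatibly on the two categories. One supported away from $X$, and trivially graded there, acts as the identity on $\F(X)$.

\item[(G2)] Through the closed-open map, a class in $H^*(X)$ acts as a natural endomorphism of the identity of $H^*(\Tw\F(X))$. On $Q_v$ it acts by its restriction. This action is natural for symplectomorphisms. A compactly supported map fixes $H^j(X)$ for $j<n$, because $H^j_c(X)=0$.

\item[(G3)] The open-closed map followed by integration gives a trace $\Tr$ on the Hochschild homology of $\F(X)$, defined over $\Z$ and supported in degree $n$ \cite{Ga}. The value $\Tr(\w_v)$ is a unit. The trace does not depend on perturbation data, so graded symplectomorphisms preserve it.

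\item[(G4)] The twist $\tau_v$ shifts the brane $Q_v$ by the amount in \eqref{e:shift} \cite{Se00}. Indeed, the shift is minus the number of conjugate points along the geodesics used to define the twist. This number is $n-1$ for a sphere and $(d_v-1)+(n-1)$ for a projective space.
\end{itemize}

\section{Twisting complexes into a single layer}\label{s:linear}

In this section the field is algebraically closed and \emph{all $m_v\le2$}. We forget the Floer grading and grade $A$ by length: arrows and the $h_v$ have length $1$, and the $\w_v$ have length $2$.

\subsection{Layers and reflections}

Let $\D$ be the homotopy category of bounded complexes of finitely generated graded projective $A$-modules. In a minimal complex, a summand $P_v$ generated in homological degree $j$ and internal degree $r$ lies in \emph{layer} $j+r$. The differential does not raise layers, so the layers define a bounded t-structure on $\D$. Its cohomology $H^k(E)$ is the $k$-th layer of $E$, and its heart $\cH$ has finite length.

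Let $\sigma$ be the simultaneous shift of the two gradings which preserves layers. The simple objects of $\cH$ are the $\sigma^rP_v$. We suppress $\sigma$ from the notation, write $S_v$ for these simple objects, and put
\[
\Hom^k(E,F)=\bigoplus_r\Hom_\D(E,\sigma^rF[k]).
\]
Since $A$ is symmetric, $\Hom^k(E,F)\cong\Hom^{2-k}(F,E)^*$. We write $E\perp F$ if all these groups vanish. For a set $J$ of vertices, $\cH_J$ consists of the objects of $\cH$ whose composition factors are $S_j$ with $j\in J$.

Let $[E]=\sum_k(-1)^k[H^k(E)]$ be the dimension vector, with $[S_v]=\ve_v$. The Euler form is the symmetric form with
\[
(\ve_v,\ve_v)=\begin{cases}2&m_v=1,\\1&m_v=2,\end{cases}
\qquad
(\ve_u,\ve_v)=\begin{cases}-1&u,v\text{ adjacent},\\0&u\neq v\text{ not adjacent}.\end{cases}
\]
The reflections $s_v$ in the $\ve_v$ generate the Weyl group of a symmetrizable Cartan matrix.

Computing $T_v$ on the simple objects gives the following properties.

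\begin{itemize}
\item[(T1)] The cone of $E\to T_vE$ is built from shifts of $S_v$. It is zero if $E\perp S_v$.
\item[(T2)] $T_vS_v=S_v[-1]$, and $T_vS_u\in\cH$ for $u\neq v$. Hence $T_v\cH\subset\D^{[0,1]}$, or equivalently $T_v^{-1}\cH\subset\D^{[-1,0]}$.
\item[(T3)] $[T_vE]=s_v[E]$.
\end{itemize}

For $M\in\cH$, the object $H^1(T_vM)$ lies in $\cH_{\{v\}}$, and $\Hom^0(H^1(T_vM),S_v)=\Hom^0(M,S_v)$. This and the dual observation give
\begin{equation}\label{e:stay}
T_vM\in\cH\iff\Hom^0(M,S_v)=0,\qquad T_v^{-1}M\in\cH\iff\Hom^0(S_v,M)=0 .
\end{equation}

For a reduced word $w=s_{j_1}\cdots s_{j_r}$ put $T_w=T_{j_1}\cdots T_{j_r}$.

\begin{lemma}\label{l:tilt}
Let $w$ be a reduced word in the letters of $J$.
\begin{enumerate}
\item[(1)] $T_w\cH\subset\D^{[0,1]}$ and $T_w^{-1}\cH\subset\D^{[-1,0]}$.
\item[(2)] Each $M\in\cH$ has a subobject $N$ with $T_wN\in\cH$ and $T_w(M/N)\in\cH[-1]$. Moreover $M/N\in\cH_J$.
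\item[(3)] $T_wS_j$ lies in $\cH$ if $w\ve_j>0$, and in $\cH[-1]$ otherwise. If $w^{-1}\ve_j>0$, then $T_w^{-1}S_j\in\cH$.
\end{enumerate}
\end{lemma}

\begin{proof}
If (1) holds, the hearts $\cH$ and $T_w^{-1}\cH$ differ by a tilt at a torsion pair \cite{HRS}. This gives $N$. The quotient $M/N$ lies in $\cH_J$ because $T_w$ does not move terms outside $J$ between layers. A simple object of either heart is torsion or torsion-free, and its class decides which. This gives (3).

We prove (1) by induction. Suppose it holds for $w$ and that $s_jw$ is reduced. Then $w^{-1}\ve_j>0$, so for $M\in\cH$,
\[
\Hom^0(H^1(T_wM),S_j)=\Hom^{-1}(M,T_w^{-1}S_j)=0 .
\]
By \eqref{e:stay} and (T2), $T_jT_wM\in\D^{[0,1]}$. The second inclusion in (1) is equivalent to the first.
\end{proof}

\subsection{Harmonic vectors}

Call $J$ \emph{of finite type} if the form is positive definite on $\R^J$. Then the Weyl group $W_J$ is finite, and the inverse Gram matrix of $J$ has nonnegative entries. For a vector $\alpha$, let $\alpha^J$ be the unique vector which agrees with $\alpha$ outside $J$ and is orthogonal to $\R^J$. If $\alpha\ge0$, then $\alpha^J\ge0$. We write $|\alpha|$ for the sum of the coordinates of $\alpha$.

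Vinberg's trichotomy \cite[Theorem 4.3]{Kac} has the following consequence.

\begin{itemize}
\item[(V)] Let $C$ be a connected set of vertices and $x\ge0$. If $(x,\ve_j)\ge0$ for all $j\in C$, with at least one strict inequality, then $C$ is of finite type.
\end{itemize}

\subsection{Splitting off an extreme layer}

\begin{prop}\label{p:split}
Let $I$ be a set of vertices and let $E_0\in\D^{[a,b]}$ with $a<b$. Assume that $\Hom^{<0}(E_0,E_0)=0$, that $\Hom^0(E_0,E_0)$ is a product of copies of the field, and that $H^a(E_0)\in\cH_I$. Then there is $g\in B_I$ such that $gE_0\in\D^{[a,b]}$ and $H^a(gE_0)[-a]$ is a direct summand of $gE_0$, possibly zero.

The same holds for the top layer if $H^b(E_0)\in\cH_I$ instead.
\end{prop}

\begin{proof}
Consider pairs $(E,J)$, where $E\in\D^{[a,b]}$ lies in the $B_I$-orbit of $E_0$ and $J\subset I$ is of finite type. The \emph{height} of such a pair is $\big|[H^a(E)]^J\big|$. Heights are nonnegative rational numbers with bounded denominators. Choose a pair of least height, and among those one with $J$ as small as possible.

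Let $\mathcal O$ be the set of objects of the $B_J$-orbit of this $E$ which lie in $\D^{[a,b]}$. The vector $x=[H^a(E)]^J$ is the same for all $E\in\mathcal O$. For $E\in\mathcal O$ write
\[
M=H^a(E),\qquad [M]=x+\beta,\qquad\beta\in\R^J .
\]
Call a subobject $N\subset M$ \emph{large} if $M/N\in\cH_J$.

\medskip
\noindent\emph{Step 1: $(x,\ve_i)\le0$ for every vertex $i$.}

If $i\in J$ the pairing is zero. If $i\notin I$, then $x_i=0$ and the claim is clear. Suppose that $i\in I\setminus J$ and $(x,\ve_i)>0$. By (V), the set $J'=J\cup\{i\}$ is of finite type. The vector $x-x^{J'}$ is nonzero, and it is nonnegative because the inverse Gram matrix is. So $(E,J')$ has smaller height, a contradiction.

\medskip
\noindent\emph{Step 2: $\beta_j>0$ for every $E\in\mathcal O$ and $j\in J$.}

The pair $(E,J\setminus\{j\})$ has height $|x|+\beta_j\big|\ve_j^{J\setminus\{j\}}\big|$. By the choice of $J$, this is strictly larger than $|x|$.

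\medskip
\noindent\emph{Step 3: Let $E\in\mathcal O$, and suppose $H^b(E)$ has no nonzero quotient in $\cH_J$. For every nonzero linear function $\theta$ on $\R^J$, there is a large $N\subset M$ with $\theta([M/N])>\theta(\beta)$.}

Choose $w\in W_J$ such that $-\theta\circ w^{-1}$ is nonnegative on all $\ve_j$, $j\in J$. Lemma \ref{l:tilt}(2) gives $T_wH^b(E)\in\cH$, so $T_wE\in\mathcal O$. Let $N\subset M$ be the subobject from the same lemma. Then $H^a(T_wE)=T_wN$ has class $x+w(\beta-[M/N])$. By Step 2, all $J$-coordinates of $w(\beta-[M/N])$ are positive. Applying $-\theta\circ w^{-1}$ proves the claim.

\medskip
For $a\le l\le b$, consider the following condition on $E\in\mathcal O$:
\[
(*_l)\qquad H^k(E)\perp M\quad\text{and}\quad H^k(E)\perp S_j\qquad\text{for all }k>l\text{ and }j\in J .
\]
Condition $(*_b)$ is empty, and $(*_a)$ implies that $M[-a]$ is a summand of $E$. It remains to pass from $(*_l)$ to $(*_{l-1})$ when $l>a$. Write $Y=H^l(E)$.

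\medskip
\noindent\emph{Step 4: $(*_l)$ implies $\Hom^r(Y,M)=0$ for $r=0,1$.}

An element of this group is a map $Y[-l]\to M[r-l]$. Precomposition with $\tau_{\le l}E\to Y[-l]$ is injective on such maps, for degree reasons. Since $\tau_{>l}E\perp M$, the composite extends to a map $f:E\to M[r-l]$.

Follow $f$ by the natural map $M[r-l]\to E[a+r-l]$. The result is an endomorphism of degree $a+r-l\le0$. If this degree is zero, it induces zero on all layers. By the hypotheses on $E_0$ it vanishes in either case. So $f$ factors through
\[
(\tau_{>a}E)[a+r-l-1]\in\D^{>l},
\]
and therefore through $\tau_{>l}E$. Thus $f=0$.

\medskip
\noindent\emph{Step 5: Keeping $(*_l)$, we may assume that $Y$ has no nonzero quotient in $\cH_J$.}

Choose a longest reduced word $w$ in $W_J$ with $T_w^{-1}M\in\cH$, and put $E'=T_w^{-1}E$. Then $E'\in\mathcal O$, and its layers above $l$ are those of $E$. Its bottom layer $M'$ contains $T_w^{-1}M$, and is built from $M$ and the $S_j$ by (T1). So $E'$ satisfies $(*_l)$. Its $l$-th layer is $Y'=H^0(T_w^{-1}Y)$.

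Suppose $Y'$ surjects onto $S_j$ for some $j\in J$. Then $\Hom^0(Y,T_wS_j)\ne0$. By Lemma \ref{l:tilt}(3), $w\ve_j>0$, so $ws_j$ is reduced. Step 4, applied to $E'$, gives $\Hom^0(S_j,M')=0$. By \eqref{e:stay}, $T_j^{-1}T_w^{-1}M\in\cH$. This contradicts the choice of $w$. We now replace $E$ by $E'$.

\medskip
\noindent\emph{Step 6: $E$ satisfies $(*_{l-1})$.}

Step 3 applies to $E$. This follows from Step 5 if $l=b$, and from $(*_l)$ if $l<b$. For a large $N\subset M$, Steps 4 and 5 give $\Hom^0(Y,N)=\Hom^1(Y,N)=0$. Let $\theta$ be the restriction of $([Y],-)$ to $\R^J$. Then
\begin{equation}\label{e:key}
0\le\dim\Hom^2(Y,N)=([Y],[N])=([Y],x)+\theta(\beta)-\theta([M/N]).
\end{equation}
By Step 1, $([Y],x)\le0$. If $\theta\ne0$, Step 3 contradicts \eqref{e:key}. So $\theta=0$, and \eqref{e:key} shows that $Y\perp N$ for every large $N$. In particular $Y\perp M$.

Finally let $j\in J$. Apply Step 3 to the $j$-th coordinate function. Since $\beta_j>0$, the simple object $S_j$ occurs in $M/N$ for some large $N$. Hence $S_j\cong N'/N''$ for two large subobjects $N''\subset N'$, and $Y\perp S_j$.

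\medskip
This proves the first statement. For the second, run the same argument in the opposite category, with $T_v$ and $T_v^{-1}$ exchanged.
\end{proof}

\subsection{Consequences}

A \emph{framing} of a set $I$ of vertices assigns to each $i\in I$ a neighboring sphere vertex $\hat\imath\notin I$. We require the $\hat\imath$ to be distinct and pairwise non-adjacent.

\begin{prop}\label{p:planes}
\begin{enumerate}
\item[(1)] Let $I$ be framed, and let $E_i\in\D$ for $i\in I$. Assume $\dim\Hom^*(E_i,E_j)\le2\delta_{ij}$, and that the only term of $E_i$ outside $I$ is one copy of $P_{\hat\imath}$. Then some $g\in B_I$ takes every $E_i$ to a shift of $P_{\hat\imath}$.
\item[(2)] If $E\neq0$ and $\dim\Hom^*(E,E)\le2$, then some composition of twists and their inverses takes $E$ to a shift of $P_v$ for a sphere vertex $v$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) By duality, $\Hom^*(E_i,E_i)$ is one-dimensional in degrees $0$ and $2$. Shift $E_i$ so that $P_{\hat\imath}$ lies in layer $0$, and put $E=\bigoplus E_i$. For $g\in B_I$, every nonzero summand of $gE$ has a term outside $I$. So Proposition \ref{p:split} lets us remove the negative layers one at a time, and then the positive layers. We may therefore assume $E\in\cH$.

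Write $[E]=\kappa+\gamma$, where $\kappa=\sum\ve_{\hat\imath}$ and $\gamma\ge0$ is supported in $I$. Since $([E],[E])=2\#I=(\kappa,\kappa)$, we have
\[
([E],\gamma)=-(\kappa,\gamma)\ge|\gamma| .
\]
If $\gamma\ne0$, then $([E],\ve_j)>0$ for some $j\in I$. So one of $\Hom^0(S_j,E)$ and $\Hom^0(E,S_j)$ is nonzero. They are not both nonzero, since no endomorphism of $E$ has image $S_j$. By \eqref{e:stay}, one of $T_j^{\pm1}E$ lies in $\cH$, and its class $s_j[E]$ is smaller. By induction we reach $\gamma=0$.

(2) Take $I$ to be the set of all vertices. Since $E$ is indecomposable, Proposition \ref{p:split} lets us assume $E\in\cH$ after a shift. As $([E],[E])=2$, some $j$ has $([E],\ve_j)>0$. If both groups above are nonzero, then $E\cong S_j$ and $(\ve_j,\ve_j)=2$. Otherwise we reduce the class as in (1).
\end{proof}

\section{From projective spaces to projective planes}\label{s:planes}

We return to arbitrary $m_v$. The field is algebraically closed in the first two subsections.

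\subsection{Gradings on rigid objects}

The use of an extra grading on rigid Lagrangians is due to Seidel \cite{Se12}.

\begin{lemma}\label{l:grade}
Let $A$ carry a cohomological grading and a second grading, called weight. Let $(P,\delta)$ be a dg module with $P$ finitely generated and projective. If $H^1(\End(P,\delta))=0$, then $P$ has a compatible weight grading for which $\delta$ has weight zero.
\end{lemma}

\begin{proof}
Choose any weight grading of $P$, and let $G$ be the group of degree zero automorphisms of $P$. Then $G\rtimes\mathbb G_m$ acts on the scheme of differentials on $P$. The tangent space at $\delta$ is the space of $1$-cocycles. The $G$-orbit has the dimension of the space of $1$-coboundaries, so it is open. Hence the subgroup of $\mathbb G_m$ preserving this orbit is open, and is all of $\mathbb G_m$.

The stabilizer of $\delta$ therefore surjects onto $\mathbb G_m$, and so does one of its maximal tori. This torus contains a cocharacter lifting $z\mapsto z^r$ for some $r\geq1$. The cocharacter grades $(P,\delta)$ by $\frac1r\Z$. Decompose by the class of the weight modulo $\Z$, and shift the weights of each summand into $\Z$.
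\end{proof}

\subsection{A deformation without cancellation}

Here we work with bounded complexes of finitely generated projective modules, with no internal grading. Call such a complex $E$ over $A$ \emph{admissible} if $\Hom(E,E[1])=0$ and each $h_v$ acts null-homotopically on $E$. The twists $T_v^{\pm1}$ preserve admissibility.

Let $\K'$ be an algebraic closure of $\K((\lambda))$. Let $A'$ be the algebra over $\K'$ with the same tree as $A$, and with each $m_v\ge3$ replaced by $2$.

\begin{prop}\label{p:transfer}
To each admissible complex $E$ over $A$ one can assign a complex $E'$ over $A'$ such that
\begin{enumerate}
\item[(1)] $\dim V_v(E')=\dim V_v(E)$ for all $v$;
\item[(2)] $\dim\Hom(E',F'[j])\le\dim\Hom(E,F[j])$ for all $j$;
\item[(3)] $(T_v^{\pm1}E)'\cong T_v^{\pm1}E'$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\mathcal A$ be the algebra over $\K[[\lambda]]$ obtained from $A$ by imposing
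\[
\w_v=h_v^{m_v}+\lambda h_v^2
\]
in place of $\w_v=h_v^{m_v}$ whenever $m_v\ge3$. It is free with the same basis as $A$. At such a vertex the vertex algebra is $\K[[\lambda]][h]/h^3(h^{m-2}+\lambda)$. Over $\K'$ this splits into a factor where $h^3=0$ and a factor where $h$ is invertible. The second factor annihilates the arrows. After rescaling $h$, we see that $A'$ is a direct factor of $\mathcal A\otimes\K'$.

\medskip
\noindent\emph{A normal form.} Take $E$ minimal, and write $\delta=\delta_0+\sum_vU_v$. Here $\delta_0$ collects the arrows, and $U_v$ has entries in the radical of $e_vAe_v$. Write $\delta_0^2=\sum_v\mu_v\w_v$ with $\mu_v\in\End(V_v)$. The equation $\delta^2=0$ is equivalent to
\begin{equation}\label{e:MC}
U_v^2+\mu_v\w_v=0\qquad\text{for all }v .
\end{equation}

Fix $v$ with $m=m_v\ge3$, and drop it from the notation. Write $U=uh+u_2h^2+\dots+u_mh^m$. Then $u^2=0$. Choose a null-homotopy of $h$ on $E$, and let $s\in\End(V)$ be the $v$-component of its constant term. The coefficient of $h$ in the homotopy equation gives
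\[
us+su=1 .
\]
The coefficients of the arrows show that the constant term anticommutes with $\delta_0$. Hence $s$ commutes with $\mu$.

If $y$ has degree one and $uy+yu=0$, then $y=u(sy)-(sy)u$. For $j\ge2$, conjugation by $1+sy\,h^{j-1}$ therefore subtracts $y$ from $u_j$. It does not change $\delta_0$ or the lower coefficients of $U$. Using \eqref{e:MC}, we can in this way remove $u_2,\dots,u_{m-2}$ in turn.

The coefficient of $h^m$ in \eqref{e:MC} now reads $uu_{m-1}+u_{m-1}u=-\mu$. So $u$ commutes with $\mu$. Replace $s$ by $sus$. We still have $us+su=1$ and $s\mu=\mu s$, and in addition $s^2=0$. Since $u_{m-1}+\mu s$ anticommutes with $u$, one more conjugation gives
\[
U=uh-\mu s\,h^{m-1}+t\,\w
\]
for some $t\in\End(V)$.

\medskip
\noindent\emph{The lift.} Over $\mathcal A$ put
\[
U_\lambda=uh-\mu s\,(h^{m-1}+\lambda h)+t\,\w .
\]
Since $u^2=s^2=0$ and $h\w=0$, we get $U_\lambda^2=-\mu\,h(h^{m-1}+\lambda h)=-\mu\w$. Make this replacement at each vertex with $m_v\ge3$, and keep the rest of $\delta$. Then \eqref{e:MC} holds over $\mathcal A$. We obtain a complex $\mathcal E$ which lifts $E$ and whose differential has no constant terms. Define
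\[
E'=\mathcal E\otimes_{\mathcal A}A'.
\]
This complex is minimal, which proves (1). Semicontinuity proves (2).

\medskip
\noindent\emph{Twists.} Any two lifts of $E$ are homotopy equivalent, as in \cite{Ri}. Indeed, $H^1$ of the morphism complex between them vanishes by Nakayama's lemma. So the identity of $E$ lifts, and the lift is an equivalence.

The formula for $T_v$ makes sense over $\mathcal A$, and $T_v\mathcal E$ is a lift of $T_vE$. The formula also commutes with passing to the factor $A'$. For this, note that $h\otimes1-1\otimes h$ is invertible when $h$ is invertible on one tensor factor and nilpotent on the other. Hence $(T_vE)'\cong T_vE'$. Applying this to $T_v^{-1}E$ gives the statement for the inverse.
\end{proof}

\subsection{Straightening spherical objects}

Now $\K$ is arbitrary again, and $A$ has its Floer grading.

\begin{thm}\label{t:algebra}
\begin{enumerate}
\item[(1)] Let $I$ be framed, and let $E_i\in\Tw A$ for $i\in I$. Assume that $\Hom^*(E_i,E_i)\cong H^*(S^n)$, that $\Hom^*(E_i,E_j)=0$ for $i\ne j$, and that $V_u(E_i)\cong V_u(P_{\hat\imath})$ for $u\notin I$. Then there is $g\in B_I$ with $gE_i\cong P_{\hat\imath}$ for all $i$.
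\item[(2)] If $E\in\Tw A$ and $\Hom^*(E,E)\cong H^*(S^n)$, then some composition of twists and their inverses takes $E$ to a shift of $P_v$ for a sphere vertex $v$.
\end{enumerate}
\end{thm}

\begin{proof}
Both conclusions say that certain minimal models have a single term. This can be read off from the dimensions of the multiplicity spaces. So we may extend scalars to $\overline\K$.

Apply Lemma \ref{l:grade} with the weight on $A$ equal to the degree. Degree minus weight then turns each of our dg modules into a bounded complex of projective $A$-modules. This operation commutes with the twists and preserves multiplicities. It also preserves total dimensions of morphism spaces. The signs in the two morphism complexes are matched by composing maps of odd weight with the parity of the homological degree.

Each resulting complex $E$ has $\sum_j\dim\Hom(E,E[j])=2$. Since $A$ is symmetric, the terms for $j$ and $-j$ are dual. So only $j=0$ contributes. Each $h_v$ acts as zero, because $0<d_v<n$. Thus $E$ is admissible.

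By Proposition \ref{p:transfer}(2), the complex $E'$ has $\Hom(E',E'[1])=0$. Apply Lemma \ref{l:grade} again, now with $A'$ in cohomological degree zero and with length as weight. This makes $E'$ an object of the category $\D$ of $A'$. Proposition \ref{p:planes} provides $g$ such that each $gE'$ has a single term. By Proposition \ref{p:transfer}(1) and (3), so does each $gE$.
\end{proof}

\section{Functors which fix the cores}\label{s:rigid}

Let $\K$ be a prime field. Put $R=\Z_{(p)}$ if $n\ge4$ and $\K=\Z/p$, and put $R=\K$ otherwise. Let $Z\subset T$ be a subtree of type $D_4$ consisting of sphere vertices. For a projective vertex $v$, let $\eta_v$ be the natural endomorphism in (G2) of a class which restricts to $h_v$ on $Q_v$.

\begin{prop}\label{p:rigid}
Let $\Psi:A\to\Tw\F(X)$ be an $A_\infty$-functor over $R$. Assume:
\begin{enumerate}
\item[(a)] over $\K$, the functor $\Psi$ is fully faithful and $\Psi P_v\cong P_v$ for all $v$;
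\item[(b)] on the cores indexed by $Z$, the functor $\Psi$ is isomorphic to the inclusion;
\item[(c)] $\Psi(h_v)$ is the value of $\eta_v$ on $\Psi P_v$, for each projective vertex $v$;
\item[(d)] $\Psi$ preserves $\Tr$.
\end{enumerate}
Then $\Psi$ is isomorphic to the inclusion.
\end{prop}

\subsection{The linear term}

The morphism complexes between $P_v$ and $\Psi P_v$ are finite and free over $R$, and they have no $H^1$ over $\K$. By Nakayama's lemma, the isomorphisms in (a) lift to isomorphisms over $R$. So $\Psi$ is isomorphic to a strictly unital $A_\infty$-automorphism $F$ of $A$ which fixes the idempotents.

The algebra automorphism $F^1$ rescales each basis element, and by (c) it fixes the $h_v$. The relations $pq=\w_v$ show that it multiplies all $\w_v$ by the same unit. By (b) this unit is $1$. Since $T$ is a tree, we can rescale the isomorphisms $\Psi P_v\cong P_v$ so that $F^1$ also fixes the arrows. Thus we may assume $F^1=\mathrm{id}$.

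We will modify $F$ by homotopies \cite[Section 1h]{Se08}. A homotopy whose first component is $\xi^{s-1}$ changes $F^s$ by the Hochschild coboundary of $\xi^{s-1}$, and leaves the lower terms alone. All Hochschild complexes are normalized and taken relative to the idempotents. We write $b$ for the Hochschild boundary and $B$ for the Connes operator.

\subsection{The case $n\ge4$}

On a vertex algebra $R[h]/h^{m+1}$, the morphism $F$ is homotopic to the identity. Indeed, the two become homotopic after precomposition with the projection from the free algebra $R[h]$. The homotopy descends for degree reasons, as in Lemma \ref{l:formal}. So we may assume that $F$ is the identity on each vertex algebra.

Consider a component $F^s$ with $s\ge2$. If exactly one input is an arrow, the output has degree greater than $n/2$, and so vanishes. If at least two inputs are arrows, the output has degree at least $n+s-3$. For $s=2$ the degree is $n-1$, where $A$ is zero. So only the following values can be nonzero:
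\[
F^3(h,p,q),\qquad F^3(p,q,h),\qquad F^3(q,h,p).
\]
Here $h=h_v$ has degree $2$, and $p,q$ are the arrows of an edge at $v$ with $pq=\w_v$.

A homotopy with $\xi^2(q,h)\in Rq$ removes the second value. One with $\xi^2(h,p)\in Rp$ then removes the third. We are left with $F^3(h,p,q)=c\,\w_v$ for some $c\in R$.

The chain $h[p|q]$ has boundary $\pm h[\w_v]$. The first Hochschild homology of $R[h]/h^{m+1}$ is its module of K\"ahler differentials. In that module $h\,d(h^m)=m\,h^m\,dh$ is killed by $m+1$. So there is a chain $z'$ of the vertex algebra for which
\[
z=(m+1)\,h[p|q]+z'
\]
is a cycle. We have $F_*z=z\pm(m+1)c\,\w_v$, so (d) gives $(m+1)c=0$. Since $R$ is a domain of characteristic zero, $c=0$. This holds for every $v$ and every edge at $v$. Hence $F=\mathrm{id}$.

\subsection{The case $n=3$}

By \eqref{e:three}, the only possible higher term is $F^4$. It takes closed paths of four arrows to multiples of the $\w_v$. We must show that this Hochschild cocycle is a coboundary.

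The algebra $A$ is graded symmetric, so Hochschild cochains are dual to Hochschild chains. It suffices to show that $F^4$ pairs to zero with every cycle $1[y]$, where $y$ is a linear combination of closed paths of four arrows. Such a chain is a cycle exactly when two conditions hold: $y$ is invariant under signed rotation, and $y$ is killed by multiplying any two neighboring letters.

Let $z$ be a cycle which is a combination of chains $a_0[a_1|a_2|a_3]$ of total length four. The $\w_v$ all define the same Hochschild class $\w$, and
\[
[F_*z]=[z]\pm\langle F^4,Bz\rangle\,\w .
\]
So (d) gives
\begin{equation}\label{e:B}
\langle F^4,Bz\rangle=0 .
\end{equation}
If $1[y]$ is a cycle, then $y$ itself, read as a chain $a_0[a_1|a_2|a_3]$, is a cycle $z$ with $Bz=4\cdot1[y]$. This finishes the proof unless $\K=\Z/2$.

Let $\K=\Z/2$. For a vertex $v$ and a neighbor $i$, let $p_i\in e_vAe_i$ and $q_i\in e_iAe_v$ be the arrows. Let $O_{vi}=O_{iv}$ be the sum of the two rotations of $p_iq_ip_iq_i$. For distinct neighbors $i,j$ of $v$, let $O^v_{ij}=O^v_{ji}$ be the sum of the four rotations of $p_iq_ip_jq_j$. An invariant element has the form
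\[
y=\sum y_{vi}O_{vi}+\sum y^v_{ij}O^v_{ij},
\]
and it gives a cycle exactly when
\[
y_{vi}+\sum_{j\ne i}y^v_{ij}=0\qquad\text{for all }v\text{ and all neighbors }i .
\]
Summing over $i$ gives $\sum_iy_{vi}=0$ for each $v$. On a tree this forces all $y_{vi}=0$. Then $(y^v_{ij})$ is a mod $2$ cycle in the complete graph on the neighbors of $v$. So $y$ is a sum of \emph{triangles} $O^v_{ij}+O^v_{jk}+O^v_{ki}$.

We claim that $F^4$ takes the same value on all triangles. Put
\[
z^v_{ij}=p_i[q_i|p_j|q_j],\qquad c_{vi}=\w_v[p_i|q_i],\qquad\Omega_v=1[\w_v|\w_v].
\]
The chains $1[\w_v|p_i|q_i]$ and $1[p_i|q_i|\w_v]$ are killed by $B$. Modulo their boundaries,
\[
p_i[q_i|\w_v]\equiv q_i[\w_v|p_i]\equiv c_{vi}+\Omega_v .
\]
It follows that
\begin{align*}
bz^v_{ij}&\equiv c_{vi}+c_{vj}+\Omega_v,&Bz^v_{ij}&=1[O^v_{ij}]\qquad(i\neq j),\\
bz^v_{ii}&\equiv\Omega_v+\Omega_i,&Bz^v_{ii}&=0 .
\end{align*}
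Hence $z^v_{ij}+z^v_{jk}+z^v_{ki}$ has boundary $\equiv\Omega_v$. Given triangles at $v$ and $v'$, add these two chains and the chains $z^u_{ii}$ along the path from $v$ to $v'$. After adding chains killed by $B$, we obtain a cycle $z$ such that $Bz$ is the sum of the two triangles. Now \eqref{e:B} proves the claim.

By (b), the restriction of $F^4$ to $Z$ is a coboundary. So $F^4$ vanishes on the triangle at the center of $Z$, and therefore on all triangles. This completes the proof of Proposition \ref{p:rigid}. \qed

\section{Proofs of the main theorems}

Enlarge $T$ to a tree $T^+$ in two steps. First attach a new sphere vertex $\hat v$ to each $v\in T$. Then attach a $D_4$ tree $Z$ of sphere vertices to one of the $\hat v$ by an edge. Let $X^+$ be the resulting plumbing and $A^+$ its algebra.

Conjugation by the Liouville flow moves the support of any $\phi\in\Symp_c(X)$ into a small neighborhood of the cores, without changing $\Phi_\phi$. We then extend $\phi$ to $X^+$ by the identity.

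We will prove each isomorphism of functors on the cores of $X^+$. Such an isomorphism persists under field extension, so we may take $\K$ to be a prime field. By (G1) and Lemma \ref{l:generate}, it gives the required isomorphism for $X$.

\begin{lemma}\label{l:objects}
Let $I$ be a set of vertices of $T$, and let $\phi$ be supported in a small neighborhood of $\bigcup_{i\in I}Q_i$. Then there is $g\in B_I$ with $g\Phi_\phi(P_u)\cong P_u$ for all $u\in T^+$.
\end{lemma}

\begin{proof}
The support of $\phi$ misses $L_w$ for every $w\notin I$. By \eqref{e:mult}, $\Phi_\phi$ does not change the multiplicity spaces $V_w$ of any core. The spheres $Q_{\hat\imath}$ are pairwise disjoint. So Theorem \ref{t:algebra}(1) applies to $E_i=\Phi_\phi(P_{\hat\imath})$. It gives $g\in B_I$ such that $g\Phi_\phi$ fixes $P_{\hat\imath}$ for each $i\in I$.

Let $u$ be any other vertex, and let $E$ be a minimal model of $g\Phi_\phi(P_u)$. Outside $I$ it has the same multiplicities as $P_u$. In particular it has no term $P_{\hat\imath}$ with $i\in I$. The complex
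\[
\hom(P_{\hat\imath},E)=\bigoplus_{w\text{ adjacent to }\hat\imath}V_w(E)\otimes e_wA^+e_{\hat\imath}
\]
therefore has zero differential. Its cohomology is $\Hom^*(P_{\hat\imath},P_u)$, because $g\Phi_\phi$ is an equivalence. The only neighbor of $\hat\imath$ in $I$ is $i$, so $V_i(E)\cong V_i(P_u)$. Thus $E\cong P_u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:cone}]
We show that $\Phi_{\tau_v}\cong T_v$ on $\Tw A^+$ for every vertex $v$ of $T$, spherical or projective. Lemma \ref{l:objects} with $I=\{v\}$ gives an integer $r$ with $\Phi_{\tau_v}P_u\cong T_v^rP_u$ for all $u$. Taking $u=v$, we see from \eqref{e:shift} and (G4) that $r=1$.

We check the hypotheses of Proposition \ref{p:rigid} for $\Psi=\Phi_{\tau_v}^{-1}T_v$. We have just proved (a). Condition (b) holds by (G1) and because $v$ is not adjacent to $Z$.

For (c), it suffices by (G2) to show that $T_v(h_w)$ is the value of $\eta_w$ on $T_vP_w$. For $w=v$ this holds because $T_vP_v$ is a shift of $P_v$ and $T_v$ commutes with $h_v$. For $w\ne v$, both endomorphisms lie in the one-dimensional space $\Hom^{d_w}(T_vP_w,T_vP_w)$. Precompose them with the natural map $\iota:P_w\to T_vP_w$. By naturality both give $\iota\circ h_w$. This class is nonzero, since the only boundaries in $e_wA^+e_w\subset\hom(P_w,T_vP_w)$ are multiples of $\w_w$. So the two endomorphisms agree.

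For (d), the action of a bimodule on Hochschild homology is additive in exact triangles \cite{Ke}. The functor $E\mapsto Ee_v\otimes P_v$ acts through the Hochschild homology of $R$, which lies in degree zero. So $T_v$ acts as the identity in degree $n$. Together with (G3) this gives (d).

Proposition \ref{p:rigid} now gives $\Phi_{\tau_v}\cong T_v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Apply Lemma \ref{l:objects} with $I$ the set of all vertices of $T$. By the preceding proof, the resulting $g$ is induced by a composition of the $\tau_v^{\pm1}$, which we write as $\tau^{-1}$. Put $\psi=\tau^{-1}\phi$.

The functor $\Phi_\psi$ satisfies condition (a) of Proposition \ref{p:rigid}. Conditions (b), (c) and (d) follow from (G1), (G2) and (G3) respectively. Hence $\Phi_\psi$ is isomorphic to the identity on the cores of $X^+$, and so on those of $X$. Lemma \ref{l:generate} extends this isomorphism to $\F(X)$ and $\W(X)$.
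\end{proof}

\begin{proof}[Proof of Corollary \ref{c:ADE}]
The first statement is a case of Theorem \ref{t:main}. For the second, take $\K=\mathbb C$. In type $ADE$ the action of the Artin group on $\Tw A$ by spherical twists is faithful \cite{QW}. By Theorem \ref{t:main}, the Artin group and $\pi_0\Symp_c(X)$ have the same image in the group of autoequivalences. The map to this image is the required left inverse.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:spheres}]
By Lemma \ref{l:generate}, $L$ is an object of $\Tw A$, and $HF^*(L,L)\cong H^*(S^n)$. Apply Theorem \ref{t:algebra}(2) and the isomorphisms $\Phi_{\tau_v}\cong T_v$.
\end{proof}

\end{document}
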